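# Noncommutative $L_p$-spaces remember II$_1$ factors up to mutual embedding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le p<\infty$, $p\ne2$, and let $M,N$ be II$_1$ factors with separable preduals. We prove that if $L_p(M)$ is isomorphic, as a Banach space, to a subspace of $L_p(N)$, then $M$ or $M^{op}$ embeds in an amplification of $N$. In particular, the predual of a free group factor does not embed in the predual of the hyperfinite II$_1$ factor. For factors with nontrivial fundamental group we obtain an exact criterion for $L_p(M)\cong L_p(N)$.

## 1. Introduction

Write $X\hookrightarrow Y$ for a linear isomorphic embedding and $X\cong Y$ for an isomorphism of Banach spaces. Complete boundedness is never assumed. Throughout, $1\le p<\infty$ and $p\neq2$, and $\mathcal R$ is the hyperfinite II$_1$ factor.

### Previous results

Which properties of a von Neumann algebra $M$ are determined by the Banach space $L_p(M)$? For hyperfinite algebras this is now well understood.

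- Haagerup, Rosenthal and Sukochev [HRS] separated finite from infinite algebras and classified the hyperfinite semifinite case. They also showed that the spaces $L_p(L\mathbb F_n)$, $n\ge2$, are mutually isomorphic.
- Huang and Sukochev [HS] separated type III from semifinite algebras.
- Gao, Huang and Zhu [GHZ] classified the hyperfinite type III case. Haagerup and Musat [HM] had earlier treated completely bounded isomorphisms of hyperfinite preduals.

Among II$_1$ factors with separable predual, the only previous distinctions I know of come from approximation properties. For $1<p<\infty$, Huang and Xu [HX], extending [JNRX], found such a factor whose $L_p$-space fails the approximation property. To my knowledge it was not known, for any $p\neq 2$, whether $L_p(L\mathbb F_2)\cong L_p(\mathcal R)$. Nor was it known whether two such factors can have non-isomorphic preduals. The algebras $L\mathbb F_2$ and $\mathcal R$ themselves are isomorphic as Banach spaces [Pi].

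### New results

Write $M\prec N$ if there are a nonzero corner $P$ of some $N\bar\otimes B(\ell_2(I))$, a normal unital $*$-homomorphism $\pi:M\to P$, and a faithful normal state on $P$ whose centralizer contains $\pi(M)$. In that case $\pi(M)$ is the range of a normal conditional expectation on $P$, by Takesaki's theorem.

If $M,N$ are II$_1$ factors, then $M\prec N$ means that $M$ embeds in an amplification $N^t$ with $0<t<\infty$. Indeed, the density of the state commutes with $\pi(M)$ and has a nonzero spectral projection of finite trace.

**Theorem A.** *Let $M$ be of type II$_1$ with separable predual, and suppose $L_p(M)\hookrightarrow L_p(N)$. Assume one of the following:*

1. *$2<p<\infty$, and $N$ is any von Neumann algebra;*
2. *$1\le p<2$, and $N$ has a faithful normal tracial state.*

*Then $M\prec N$ or $M\prec N^{op}$.*

For II$_1$ factors, write $M\sqsubset N$ if $M$ or $M^{op}$ embeds in some $N^t$.

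**Theorem B.** *Let $M,N$ be II$_1$ factors with separable preduals.*

1. *$L_p(M)\hookrightarrow\ell_p(L_p(N))$ if and only if $M\sqsubset N$.*
2. *$\ell_p(L_p(M))\cong\ell_p(L_p(N))$ if and only if $M\sqsubset N$ and $N\sqsubset M$.*
3. *Suppose both factors have nontrivial fundamental group (for instance, both are McDuff). Then $L_p(M)\cong L_p(N)$ if and only if $M\sqsubset N$ and $N\sqsubset M$.*

**Corollary C.**

1. *Let $M,N$ be finite with separable preduals, and let $N$ be injective. If $L_p(M)\hookrightarrow L_p(N)$, then $M$ is injective. Thus $L_p(L\mathbb F_2)\not\hookrightarrow L_p(\mathcal R)$. Also, amenability of a countable group $\Gamma$ depends only on the Banach space isomorphism class of its Fourier algebra $A(\Gamma)=L_1(L\Gamma)$.*
2. *No finite $N$ with separable predual satisfies $L_p(M)\hookrightarrow L_p(N)$ for all II$_1$ factors $M$ with separable predual. These spaces $L_p(M)$ form uncountably many isomorphism classes.*
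3. *Let $p>2$, and let $M$ be a II$_1$ factor with separable predual. Then $L_p(M)$ is crudely finitely representable in the Schatten class $S_p$ if and only if $M$ embeds in $\mathcal R^\omega$. Hence some noncommutative $L_p$-space is not crudely finitely representable in $S_p$.*

I do not treat embeddings into infinite algebras when $p<2$.

### Method

Part of our argument resembles the transference principle of Junge and Parcet [JP]. The $L_p$-norm of a sum of independent copies is governed by a diagonal term, a column variance and a row variance. It can therefore be transferred between different models of independence.

We consider copies of $T(ua)$, where $T$ is the embedding and $u$ is a random unitary of $M$. We compare the two models
$$\sum_{k,j}\varepsilon_{kj}\,u_ka_j\qquad\text{and}\qquad\sum_{k,j}\varepsilon_k\theta_j\,u_ka_j ,$$
where $\varepsilon,\theta$ are random signs. For suitable $a_j$, their norms in $L_p(M)$ are far apart. If $M\not\prec N$ and $M\not\prec N^{op}$, their images have almost the same variances, and comparing their norms gives a contradiction. Our variables are only almost uncorrelated, so we prove the required norm comparisons directly (Lemmas 6 and 7).

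The main new step is the decorrelation result, Proposition 3. For hyperfinite $M$ one can average $T$ over finite-dimensional unitary groups, as in [GHZ]. In general no invariant average is available. We use a random walk on the unitary group instead, as in the theory of noncommutative Poisson boundaries [DP]. Martingale convergence and the linearity of $T$ then produce an exact representation of $M$.

## 2. Preliminaries

Inner products are antilinear in the first variable. For general $N$ we use Haagerup's $L_p$-spaces. We need three known theorems.

**(K) Khintchine's inequality** [LP, HJX]. For $2\le q<\infty$, with constants depending only on $q$,
$$\Big(\mathbb E\Big\|\sum\varepsilon_kx_k\Big\|_q^q\Big)^{2/q}\approx\Big\|\sum (x_k^*x_k+x_kx_k^*)\Big\|_{q/2}.$$

**(G) The little Grothendieck inequality** [Ha, LX]. Let $(N,\tau)$ be tracial and $2<q\le\infty$. Let $U$ be a bounded map from $L_q(N)$ to a Hilbert space, weak\*-continuous if $q=\infty$. Then some $d\in L_{(q/2)'}(N)_+$ satisfies $\|Ux\|^2\le\tau(d(x^*x+xx^*))$ for all $x$.

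**(O) Goldstein's theorem** [Go]. Suppose a bounded bilinear form on a C\*-algebra vanishes on all pairs of self-adjoint elements with product zero. Then it equals $\varphi(xy)+\psi(yx)$ for some bounded functionals $\varphi,\psi$.

### The random walk

In Sections 2–6, $M$ is as in Theorem A. It has a faithful normal tracial state $\tau$ and centre-valued trace $E_Z$. Choose projections $e_k$ with $E_Z(e_k)=1/k$. Choose a countable $\|\cdot\|_2$-dense subgroup $G$ of the unitary group containing every $1-2e_k$.

Let $\mu$ be a symmetric probability on $G$ with $\mu(v)>0$ for all $v$. Let $v_1,v_2,\dots$ be independent with law $\mu$, and put
$$W_k=v_k\cdots v_1,\qquad P_k=v_1\cdots v_k,\qquad \nu_\ell=\frac1\ell\sum_{k=1}^\ell\mu^{*k}.$$
A *limit mean* is a functional $m(F)=\lim_{\ell\to\omega}\int F\,d\nu_\ell$ on $\ell_\infty(G)$, where $\omega$ is a free ultrafilter. We use three standard facts.

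**(M1)** We have $\mu*\nu_\ell=\nu_\ell*\mu$ and $\|\nu_\ell*\mu-\nu_\ell\|_1\le2/\ell$. Hence $\sum_v\mu(v)\,m(F(\cdot\,v))=m(F)$.

**(M2)** For a unitary representation $\sigma$ of $G$, the operators $\int\sigma\,d\nu_\ell$ converge strongly to the projection onto the $G$-fixed vectors. In particular, for $x\in M$, both $\int uxu^*d\nu_\ell$ and $\int u^*xu\,d\nu_\ell$ tend to $E_Z(x)$ in $L_2$.

**(M3)** Let $F$ be a bounded function from $G$ to a reflexive Banach space. Then $m(F)$ exists as a weak limit and lies in the norm-closed convex hull of $F(G)$.

### Modules

A *module* is a Hilbert space with a unital $*$-representation of $N^{op}$, not necessarily normal, written on the right. For vectors $h,h'$ put
$$\rho_h(z)=\langle h,hz\rangle\quad(z\in N),\qquad [h,h']=\sup_{z\in N,\ \|z\|\le1}|\langle h,h'z\rangle| .$$

Call $h$ *normal* if $\rho_h$ is normal. The normal vectors form a closed submodule. Bounded module maps $A$ preserve normality, since $\rho_{Ah}\le\|A\|^2\rho_h$.

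The bracket is symmetric, is a seminorm in each variable, and is at most $\|h\|\|h'\|$. It satisfies $[h,Ah']=[A^*h,h']$. Applying Cauchy–Schwarz to $\langle\sum h_jz_j,h\rangle$ gives
$$\sum_j[h_j,h]\le\|h\|\Big(\sum_{i,j}[h_i,h_j]\Big)^{1/2}.\tag{1}$$

## 3. Decorrelation

The first lemma is a form of the averaging argument behind Popa's intertwining theorem [Po].

**Lemma 1.** *Assume $M\not\prec N$. Let $\pi$ be a normal unital representation of $M$ by module maps on a module $\mathcal K$. If $\xi,\eta\in\mathcal K$ and $\xi$ is normal, then $\int[\xi,\pi(w)\eta]\,d\nu_\ell(w)\to0$.*

*Proof.* The projection onto the normal vectors commutes with both actions, so we may assume all vectors are normal. The commutant $P$ of the right action is then a corner of some $N\bar\otimes B(\ell_2(I))$, and it contains $\pi(M)$.

Take $a,b\in L_2(P)_+$ with $\|xa\|_2=\|x\xi\|$ and $\|xb\|_2=\|x\eta\|$ for all $x\in P$. For a contraction $z\in N$, the form $(xa,yb)\mapsto\langle x\xi,y\eta z\rangle$ is given by a contraction on $L_2(P)$ commuting with the left action. That contraction is right multiplication by an element of $P$. Hence $[\xi,\eta]\le\|ab\|_1$. By Hölder's inequality,
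$$[\xi,\eta]^2\le\|a^{1/2}\|_4^2\,\|a^{1/2}b^{1/2}\|_2^2\,\|b^{1/2}\|_4^2=\|\xi\|\|\eta\|\operatorname{tr}(ab).$$

Replacing $\eta$ by $\pi(w)\eta$ replaces $b$ by $\pi(w)b\pi(w)^*$. By (M2), the $\nu_\ell$-averages of these elements converge to some $b_0\ge0$ commuting with $\pi(M)$.

If $b_0\ne0$, the functional $\operatorname{tr}(b_0^2\,\cdot)$, normalized and restricted to its support corner, shows that $M\prec N$. So $b_0=0$, and $\int[\xi,\pi(w)\eta]^2d\nu_\ell\to0$. ∎

**Lemma 2.** *Let $\beta$ be a sesquilinear form on $M$ with $|\beta(x,y)|\le C\|x\|_t\|y\|_t$ for some $t<\infty$. Suppose that*
$$\beta(v,v)=\beta(1,1)\quad(v\in G),\qquad \sum_v\mu(v)\beta(vx,vy)=\beta(x,y)\quad(x,y\in M).$$
*Then $\beta(ux,uy)=\beta(x,y)$ for every unitary $u\in M$.*

*Proof.* By density, $\beta(u,u)$ is constant on the whole unitary group. For orthogonal projections $e,f$, take $u=\lambda e+\lambda'f+(1-e-f)$ with $\lambda,\lambda'\in\mathbb T$. The coefficient of $\bar\lambda\lambda'$ in $\beta(u,u)$ gives $\beta(e,f)=0$.

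By the spectral theorem, (O) applies to $(x,y)\mapsto\beta(x^*,y)$. So
$$\beta(x,y)=\varphi(x^*y)+\psi(yx^*).$$
Each functional $\beta(x,\cdot)$ is normal, so we may replace $\varphi,\psi$ by their normal parts.

The second hypothesis with $x=1$ gives $\psi(y)=\sum_v\mu(v)\psi(vyv^*)$. By (M2), $\psi=\psi\circ E_Z$. Thus $\psi$ is tracial, and $\beta(x,y)=(\varphi+\psi)(x^*y)$. ∎

Now let $\mathcal H$ be a module. Let $R$ be a representation of $G$ on $\mathcal H$ by bounded module maps such that
$$\sum_v\mu(v)R_v^*R_v=1.\tag{2}$$
Call $h\in\mathcal H$ *tame* if it is normal and the random functionals $\rho_{R_{W_k}h}$ converge in $L_1(\Omega;N_*)$.

**Proposition 3.** *Assume $M\not\prec N$. Let $S:M\to\mathcal H$ be linear, with $\|S(a)\|\le C\|a\|_t$ for some $t<\infty$. Suppose that $S(va)=R_vS(a)$ for $v\in G$, and that $S(1)$ is tame. Then*
$$\int[h,S(w)]\,d\nu_\ell(w)\to0\qquad\text{for every }h\in\mathcal H.$$

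*Proof.* It suffices to show that $m_w[h,S(w)]=0$ for every limit mean $m$. Every $S(a)$ is normal, because $S(v)=R_vS(1)$ and the span of $G$ is $\|\cdot\|_t$-dense in $M$.

**Step 1: a representation of $M$.** Consider the span of the functions
$$w\mapsto S(xw)z(w),\qquad x\in M,\ z\in\ell_\infty(G;N).$$
Let $\mathcal K$ be its Hausdorff completion for the form $m_w\langle f(w),f'(w)\rangle$. It is a module under the pointwise action.

Fix $z,z'\in\ell_\infty(G;N)$ and put
$$\beta(x,y)=m_w\langle S(xw)z(w),S(yw)z'(w)\rangle .$$
This form satisfies the bound in Lemma 2, and it satisfies the second hypothesis by (2). For the first hypothesis, note that $\beta(v,v)=m_w\,\rho_{S(vw)}(z'(w)z(w)^*)$. Tameness gives
$$\mu(v)\,\mathbb E\|\rho_{S(vW_k)}-\rho_{S(W_k)}\|\le\mathbb E\|\rho_{S(W_{k+1})}-\rho_{S(W_k)}\|\to0 .$$
Hence $\beta(v,v)=\beta(1,1)$ for $v\in G$.

By Lemma 2, the rule
$$\pi(x):\ S(y\,\cdot)z(\cdot)\longmapsto S(xy\,\cdot)z(\cdot)$$
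preserves inner products when $x$ is unitary. Unitaries span $M$, so $\pi$ is a well-defined unital $*$-representation of $M$ by module maps. It is normal, because $\|\pi(x)f\|\le C_f\|x\|_t$ for each generator $f$.

Define a contractive module map $V:\mathcal K\to\mathcal H$ by $\langle h',Vf\rangle=m_w\langle h',f(w)\rangle$. Then
$$V\pi(v)=R_vV\qquad(v\in G).\tag{3}$$
The range of $V$ lies in the closed submodule generated by $S(M)$, so it consists of normal vectors.

**Step 2: self-correlations.** Fix $\eta\in\mathcal K$ and put $h_0=V\eta$. We claim that
$$\Delta_J:=\frac1{J^2}\sum_{i,j=1}^J\mathbb E[R_{P_i}h_0,R_{P_j}h_0]\to0.\tag{4}$$

Put $\xi(g)=\pi(g)^*V^*R_gh_0$, which is a normal vector of $\mathcal K$. By (2) and (3),
$$\sum_v\mu(v)\xi(vg)=\pi(g)^*V^*\sum_v\mu(v)R_v^*R_vR_gh_0=\xi(g).$$
So $\xi(W_i)$ is a martingale. By (2), $\mathbb E\|\xi(W_i)\|^2\le\|h_0\|^2$. It therefore converges in $L_2(\Omega;\mathcal K)$ to a random normal vector $\xi_\infty$.

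By (3), $[R_gh_0,R_{gw}h_0]=[\xi(g),\pi(w)\eta]$. Since $P_i$ and $W_i$ have the same law, for $i<j$ we get
$$\mathbb E[R_{P_i}h_0,R_{P_j}h_0]\le\phi(j-i)+\|\eta\|\,\mathbb E\|\xi(W_i)-\xi_\infty\|,$$
where $\phi(l)=\mathbb E\int[\xi_\infty,\pi(w)\eta]\,d\mu^{*l}(w)$.

By Lemma 1 and dominated convergence, the Cesàro means of $\phi$ tend to $0$. The diagonal terms contribute $\|h_0\|^2/J$ to $\Delta_J$. This proves (4).

**Step 3: a van der Corput argument.** Put $c(l)=\mathbb E[h_0,S(P_l)]$. By (2), $[h_0,h']\le\mathbb E[R_{P_j}h_0,R_{P_j}h']$ for each fixed $h'$. Apply this conditionally with $h'=S(v_{j+1}\cdots v_l)$ to get
$$c(l-j)\le\mathbb E[R_{P_j}h_0,S(P_l)]\qquad(j<l).$$
By (1), for all $l>J$,
$$\frac1J\sum_{j=1}^Jc(l-j)\le C\Delta_J^{1/2}.$$
By (4), the Cesàro means of $c$ tend to $0$. Thus
$$m_w[V\eta,S(w)]=0\qquad\text{for every }\eta\in\mathcal K.\tag{5}$$

**Step 4: conclusion.** Given $h$, choose contractions $z(w)\in N$ with $\langle h,S(w)z(w)\rangle\ge\frac12[h,S(w)]$. Let $\eta=S(\cdot)z(\cdot)\in\mathcal K$. By (5),
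$$\|V\eta\|^2=m_w\langle V\eta,S(w)z(w)\rangle\le m_w[V\eta,S(w)]=0.$$
Hence $m_w[h,S(w)]\le2\langle h,V\eta\rangle=0$. ∎

## 4. The module and the test vectors

Fix a limit mean $m$. From now on, $\mathcal H$ is the Hausdorff completion of $\ell_\infty(G;L_2(N))$ for the form $m\langle F(\cdot),F'(\cdot)\rangle$. We set $(R_vF)(u)=F(uv)$. Then (2) is exactly (M1).

Right multiplication makes $\mathcal H$ a module over $N$. Left multiplication makes it a module over $N^{op}$, whose bracket we denote by $[\cdot,\cdot]'$. Every statement below about the first structure has a mirror version for the second.

**Lemma 4.** *The tame vectors form a closed set. Let $2<q<\infty$, $\frac1q+\frac1s=\frac12$ and $F\in\ell_\infty(G;L_q(N))$. Then $Z_k=m_u|F(uW_k)|^2$ converges in $L_1(\Omega;L_{q/2}(N))$, and $FD$ is tame for every $D\in L_s(N)$.*

*Proof.* By (2), $\mathbb E\|\rho_{R_{W_k}h}-\rho_{R_{W_k}h'}\|\le\|h-h'\|(\|h\|+\|h'\|)$. This gives closedness.

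By (M1), $Z_k$ is a bounded martingale in the reflexive space $L_{q/2}(N)$, so it converges. Finally, $\rho_{R_{W_k}(FD)}=\operatorname{tr}(D^*Z_kD\,\cdot)$. ∎

For such vectors,
$$[FD,F'D']=\|D^*\,m(F^*F')\,D'\|_1.\tag{6}$$

**Lemma 5.** *Let $\Theta:M\times M\to[0,\infty)$ be symmetric, a seminorm in each variable, and bounded on pairs of contractions. Suppose $\int\Theta(a,w)\,d\nu_\ell(w)\to0$ for each $a\in M$. Let $\delta=1/k$, $e=e_k$, $1\le r<\infty$ and $\gamma>0$. Then there are $n$ and $a_1,\dots,a_n\in eM$ with*
$$\sum_ja_ja_j^*=e/\delta,\qquad\Big\|\sum_ja_j^*a_j\Big\|_r\le2,\qquad\sum_{i\ne j}\Theta(a_i,a_j)<\gamma.$$
*In particular $\sum_j\|a_j\|_2^2=1$.*

*Proof.* Let $v=1-2e\in G$. By (M1),
$$\mu(v)\int\Theta(a,vw)\,d\nu_\ell(w)\le\int\Theta(a,\cdot)\,d(\mu*\nu_\ell)\to0.$$
Hence $\int\Theta(a,ew)\,d\nu_\ell(w)\to0$.

Put $x(w)=w^*ew-\delta$. Then $\|x(w)\|_2^2\le\frac14$, and $\int x\,d\nu_\ell\to0$ by (M2). Fix $n$. We choose $g_1,\dots,g_n\in G$ inductively so that
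$$\Big\|\sum_{i\le j}x(g_i)\Big\|_2^2\le j,\qquad \Theta(eg_i,eg_j)<\gamma\delta/n\quad(i<j).$$

Suppose $g_1,\dots,g_{j-1}$ are chosen, and let $g_j$ have law $\nu_\ell$. For large $\ell$, the left side of the first condition has mean at most $j-\frac12$. So that condition holds with probability at least $1/(2j)$. The second condition holds with probability tending to $1$. Hence a suitable $g_j$ exists.

Put $a_j=(n\delta)^{-1/2}eg_j$. The element $\sum a_j^*a_j$ is bounded by $1/\delta$ and lies within $1/(\delta\sqrt n)$ of $1$ in $L_2$. So its $L_r$-norm is at most $2$ when $n$ is large. The other two properties are immediate. ∎

In the next two sections we argue by contradiction. We assume that $M\not\prec N$, that $M\not\prec N^{op}$, and that $T:L_p(M)\to L_p(N)$ is linear with
$$\|a\|_p\le\|Ta\|_p\le C\|a\|_p .$$

## 5. Proof of Theorem A for $p>2$

Put $r=p/2$ and $\frac1s=\frac12-\frac1p$. For $a,b\in M$ define
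$$F_a(u)=T(ua),\qquad Q(a,b)=m(F_a^*F_b),\qquad Q'(a,b)=m(F_bF_a^*).$$
The forms $Q$ and $Q'$ are the column and row covariances. They take values in $L_r(N)$.

**Lemma 6.** *For all finite families $(a_j)$ in $M$, with constants depending only on $p$ and $C$,*
$$\Big\|\sum_j(Q+Q')(a_j,a_j)\Big\|_r\approx\Big\|\sum_ja_j^*a_j\Big\|_r .$$

*Proof.* Let $\lambda$ be a finitely supported probability on $G$. Apply (K) to the family $(\lambda(u)^{1/2}ua_j)_{u,j}$ and to its image under $T$. This gives
$$\Big\|\int\sum_j(F_{a_j}^*F_{a_j}+F_{a_j}F_{a_j}^*)\,d\lambda\Big\|_r\approx\Big\|\sum_ja_j^*a_j+\int u\Big(\sum_ja_ja_j^*\Big)u^*d\lambda(u)\Big\|_r .$$
By (M3), we may replace $\lambda$ by $m$ on both sides simultaneously. By (M2), the right side becomes $\|A+E_Z(A)\|_r$ with $A=\sum a_j^*a_j$. This lies between $\|A\|_r$ and $2\|A\|_r$. ∎

We next show that
$$\int\|Q(a,w)\|_r\,d\nu_\ell(w)\to0\qquad(a\in M).\tag{7}$$

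Put $A=Q(a,a)^{1/2}$ and $B_w=Q(w,w)^{1/2}$. The $2\times2$ covariance matrix of $a$ and $w$ is positive, so $Q(a,w)=Ac_wB_w$ for a contraction $c_w\in N$. The three-lines theorem for $\zeta\mapsto A^{r\zeta}c_wB_w^{r\zeta}$, followed by (6), gives
$$\|Q(a,w)\|_r^r\le\|A^rc_wB_w^r\|_1=[h,F_wD_w].$$
Here $h=F_aA^{r-1}$ is fixed, and $D_w=B_w^{r-1}$ is bounded in $L_s(N)$.

By Lemma 4, $Q(W_k,W_k)$ converges in probability in $L_r(N)$. Power maps between positive cones are norm continuous [Ra], so $D_{W_k}$ converges in probability in $L_s(N)$. Thus for each $\gamma>0$ there is a finite set $\mathcal D\subset L_s(N)$ such that
$$\mathbb P\big(\operatorname{dist}(D_{W_k},\mathcal D)>\gamma\big)<\gamma\qquad\text{for all }k.$$
Consequently
$$\int\|Q(a,w)\|_r^r\,d\nu_\ell\le C'\gamma+\sum_{D\in\mathcal D}\int[h,F_wD]\,d\nu_\ell ,$$
with $C'$ independent of $\gamma$ and $\ell$.

For each fixed $D$, the map $S(x)=F_xD$ satisfies the hypotheses of Proposition 3, by Lemma 4. So the finite sum tends to $0$, which proves (7). The mirror argument, using $M\not\prec N^{op}$, proves (7) for $Q'$.

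Apply Lemma 5 to $\Theta(a,b)=\|Q(a,b)\|_r+\|Q'(a,b)\|_r$ with $\gamma=1$. Choose signs $\theta_j$ such that $a=\sum\theta_ja_j$ has $\|a\|_2\ge1$. Since $a=ea$ and $\tau(e)=\delta$, Hölder's inequality gives $\|a\|_p^2\ge\delta^{2/p-1}$. Using Lemma 6 twice,
$$\delta^{2/p-1}\le\|a^*a\|_r\lesssim\|(Q+Q')(a,a)\|_r\le\Big\|\sum_j(Q+Q')(a_j,a_j)\Big\|_r+1\lesssim1 .$$
The constants do not depend on $\delta$. Letting $\delta\to0$ gives a contradiction. ∎

## 6. Proof of Theorem A for $1\le p<2$

We also write $\tau$ for the tracial state of $N$. Put $\alpha=\frac1p-\frac12>0$. Norms of random operators are taken with respect to $\mathbb E\otimes\tau$.

If the left or right support of $x$ has trace at most $\delta$, then
$$\|x\|_p\le\delta^\alpha\|x\|_2.\tag{8}$$
By (K) and Hölder's inequality, there is an absolute constant $\kappa$ such that
$$\Big\|\sum\varepsilon_kx_k\Big\|_4^2\le\kappa\Big\|\sum(x_k^*x_k+x_kx_k^*)\Big\|_2,\qquad\|X\|_p\ge\|X\|_1\ge\frac{\|X\|_2^3}{\|X\|_4^2}.\tag{9}$$

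### Transference between the two models

Let $\varepsilon_{kj},\varepsilon_k,\theta_j$ be independent random signs.

**Lemma 7.** *Given $c,C_0>0$, there are $\gamma_0,c'>0$, depending only on $c,C_0,p$, with the following property. Let $(y_{kj})$ be a finite family in $N$ such that $\sum\|y_{kj}\|_2^2\le C_0^2$ and*
$$\sum_{i\ne j}\Big(\Big\|\sum_ky_{ki}^*y_{kj}\Big\|_1+\Big\|\sum_ky_{kj}y_{ki}^*\Big\|_1\Big)<\gamma_0.\tag{10}$$
*Put $X=\sum\varepsilon_{kj}y_{kj}$ and $Y=\sum\varepsilon_k\theta_jy_{kj}$. If $\|X\|_p\ge2c$, then $\|Y\|_p\ge c'$.*

*Proof.* Choose $\Lambda$ with $2C_0(2C_0^2/\Lambda)^\alpha\le c$, and put $\gamma_0=c^2/(4(\Lambda+1))$. Let
$$A=\sum(y_{kj}^*y_{kj}+y_{kj}y_{kj}^*),\qquad f=1_{[0,\Lambda]}(A).$$
Then $\tau(f^\perp)\le2C_0^2/\Lambda$. By (8), the element $X-fXf=f^\perp X+fXf^\perp$ has $p$-norm at most $c$. Both sign systems are orthonormal, so
$$\|fYf\|_2=\|fXf\|_2\ge\|fXf\|_p\ge c.$$

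For fixed $\theta$, put $z_k=\sum_j\theta_jy_{kj}$. By (10), $\sum_k(z_k^*z_k+z_kz_k^*)=A+B$ with $B=B^*$ and $\|B\|_1\le\gamma_0$. Let $g=f\wedge1_{[-1,1]}(B)$, a projection depending on $\theta$. Then $\tau(f-g)\le\gamma_0$.

The decomposition $fz_kf-gz_kg=(f-g)z_kf+gz_k(f-g)$ is orthogonal in $L_2$. Therefore
$$\sum_k\|fz_kf-gz_kg\|_2^2\le\tau\big((f-g)(A+B)\big)\le(\Lambda+1)\gamma_0=c^2/4 .$$
Hence $\|gYg\|_2\ge c/2$.

For each $\theta$, the column and row square sums of $(gz_kg)_k$ add up to at most $g(A+B)g\le\Lambda+1$. By (9), $\|gYg\|_4^2\le\kappa(\Lambda+1)$. By (9) again,
$$\|Y\|_p\ge\|gYg\|_p\ge c':=\frac{(c/2)^3}{\kappa(\Lambda+1)}.\qquad∎$$

Fix $c=1/(16\kappa)$.

### Step 1: making $T$ bounded on $L_2$

We claim that there is a projection $f\in N$ such that $T_0=fT(\cdot)f$ satisfies, for some $C_0$,
$$\|T_0a\|_2\le C_0\|a\|_2,\qquad\|Ta-T_0a\|_p\le c\|a\|_2.\tag{11}$$

Let $q=p'$, and let $U:L_q(N)\to L_2(M)$ be the adjoint of $T|_{L_2(M)}$. Take $d$ from (G) and put $f=1_{[0,t]}(d)$. Then $\|U(fxf)\|^2\le2t\|x\|_2^2$. This gives the first estimate by duality.

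If $\|x\|_q\le1$, then $z=x-fxf$ has $\|z\|_q\le2$, and both its supports have trace at most $2\tau(f^\perp)$. Hence
$$\|Uz\|^2\le8\sup\{\|dg\|_{(q/2)'}:\ g\text{ a projection},\ \tau(g)\le2\tau(f^\perp)\}.$$
Since $(q/2)'<\infty$, the right side tends to $0$ as $t\to\infty$. This gives the second estimate for large $t$.

Let $\gamma_0,c'$ be given by Lemma 7 for these $c$ and $C_0$. Put $\gamma=\min(c,c')/6$. Choose $\delta$, the reciprocal of an integer, so that
$$C\delta^\alpha<c'/2,\tag{12}$$
and let $e=e_{1/\delta}$.

### Step 2: almost uncorrelated vectors

Put
$$F_a(u)=T_0(ua),\qquad F_a^L(u)=F_a(u)\,1_{[0,L]}(|F_a(u)|).$$
For $L<L'$ we have $\|F_a^{L'}-F_a^L\|^2=\|F_a^{L'}\|^2-\|F_a^L\|^2$ in $\mathcal H$. So $F_a^L$ converges to a vector $S(a)\in\mathcal H$ as $L\to\infty$.

For $F\in\ell_\infty(G;N)$ we have $|\langle F,F_a-F_a^L\rangle|\le\|F\|_\infty C_0^2\|a\|_2^2/L$. Thus $S(a)$ is the orthogonal projection of $F_a$ onto the closure of $\ell_\infty(G;N)$. In particular $S$ is linear, and $\|S(a)\|\le C_0\|a\|_2$.

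Since $R_vF_a^L=F_{va}^L$, we have $R_vS(a)=S(va)$. By Lemma 4 with $q=4$ and $D=1$, the vector $S(1)$ is tame for both module structures.

By Proposition 3, the function $\Theta(a,b)=[S(a),S(b)]+[S(a),S(b)]'$ satisfies the hypotheses of Lemma 5. Take $a_1,\dots,a_n\in eM$ from that lemma, with $r=2$ and tolerance $\gamma_0$. Fix $L$ so large that the functions $\zeta_j=F_{a_j}^L$ satisfy
$$\sum_j\|S(a_j)-\zeta_j\|^2<\gamma^2,\qquad\sum_{i\ne j}\big(\|m(\zeta_i^*\zeta_j)\|_1+\|m(\zeta_j\zeta_i^*)\|_1\big)<\gamma_0.\tag{13}$$

### Step 3: independent copies

The order of the following choices matters. Let $\Phi$ be the function on $G$ whose coordinates are $\zeta_i^*\zeta_j$, $\zeta_j\zeta_i^*$ and $u\mapsto ueu^*/\delta$. It is bounded, with values in a finite Hilbert sum of $L_2$-spaces. The last coordinate of $m(\Phi)$ is $1$.

By (13) there is $b>0$ with the following property. Whenever $\|K^{-1}\sum_{k=1}^K\Phi(u_k)-m(\Phi)\|<b$, the family $y_{kj}=K^{-1/2}\zeta_j(u_k)$ satisfies (10), and
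$$\Big\|K^{-1}\sum_ku_keu_k^*/\delta\Big\|_2\le2.\tag{14}$$

First fix $K\ge16\|\Phi\|_\infty^2/b^2$. Next, since $\|F_{a_j}(u)-F^{L'}_{a_j}(u)\|_p^p\le (L')^{p-2}C_0^2$, we may fix $L'>L$ with
$$n\sqrt K\,\sup_{u,j}\|F_{a_j}(u)-F_{a_j}^{L'}(u)\|_p\le\gamma.\tag{15}$$
The bounded function $\Psi(u)=\sum_j\|F_{a_j}^{L'}(u)-\zeta_j(u)\|_2^2$ has $m(\Psi)<\gamma^2$, by (13). By (M3), there is a finitely supported probability $\lambda$ on $G$ with
$$\Big\|\int\Phi\,d\lambda-m(\Phi)\Big\|<b/2,\qquad\int\Psi\,d\lambda<\gamma^2 .$$

Draw $u_1,\dots,u_K$ independently from $\lambda$. By the inequalities of Chebyshev and Markov, each of the events
$$\Big\|K^{-1}\sum_k\Phi(u_k)-m(\Phi)\Big\|<b,\qquad K^{-1}\sum_k\Psi(u_k)\le4\gamma^2$$
has probability at least $3/4$. Fix a sample for which both hold, and put $y_{kj}=K^{-1/2}\zeta_j(u_k)$. Then (10) and (14) hold, and $\sum\|y_{kj}\|_2^2\le C_0^2$.

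### Step 4: the contradiction

Let $X,Y$ be as in Lemma 7, and put
$$x=K^{-1/2}\sum_{k,j}\varepsilon_{kj}u_ka_j,\qquad x'=K^{-1/2}\sum_{k,j}\varepsilon_k\theta_ju_ka_j .$$
Both have $L_2$-norm $1$.

Split $F_{a_j}-\zeta_j$ at the level $L'$. In either model, the lower part contributes at most $2\gamma$ in $L_2$, by orthonormality of the signs. The upper part contributes at most $\gamma$ in $L_p$, by (15). So
$$\|T_0x-X\|_p\le3\gamma,\qquad\|T_0x'-Y\|_p\le3\gamma .$$

By Lemma 5 and (14), the column and row square sums of $x$ each have $L_2$-norm at most $2$. So (9) gives $\|x\|_p\ge1/(4\kappa)=4c$. By (11),
$$\|X\|_p\ge\|Tx\|_p-c-3\gamma\ge2c .$$
Lemma 7 now gives $\|Y\|_p\ge c'$.

On the other hand, $x'=(K^{-1/2}\sum\varepsilon_ku_k)\,e\,(\sum\theta_ja_j)$ has support of trace at most $\delta$. By (8) and (12),
$$\|Y\|_p\le C\delta^\alpha+3\gamma<c' .$$
This contradiction completes the proof of Theorem A. ∎

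## 7. Consequences

**Proof of Theorem B.**

(1) We have $\ell_p(L_p(N))=L_p(\ell_\infty\bar\otimes N)$, and $\ell_\infty\bar\otimes N$ has a faithful normal tracial state. Apply Theorem A, and cut the resulting corner by a minimal central projection that does not annihilate it. This gives $M\prec N$ or $M\prec N^{op}$, that is, $M\sqsubset N$.

Conversely, suppose $M\sqsubset N$. The algebra $N^t$ is a corner of some $M_k(N)$, and $L_p(M^{op})$ is isometric to $L_p(M)$. Using the trace-preserving conditional expectation, $L_p(M)$ is therefore isomorphic to a complemented subspace of $L_p(N)^{k^2}$.

(2) Necessity follows from (1). For sufficiency, the preceding paragraph shows that each of the two $\ell_p$-sums is isomorphic to a complemented subspace of the other. Each is isomorphic to its own square, so Pełczyński's decomposition method applies.

(3) If $N$ has nontrivial fundamental group, it contains an infinite sequence of orthogonal projections $f_j$ with each $f_jNf_j$ isomorphic to $N$. So $Y=\ell_p(X)$ is complemented in $X=L_p(N)$, say $X\cong Y\oplus Z$. Then
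$$X\cong Y\oplus Y\oplus Z\cong Y\oplus X\cong Y .$$
The same holds for $M$, and (2) applies. ∎

**Proof of Corollary C.**

(1) If $M$ is not injective, it has a nonzero central summand $M_0$ with no nonzero injective summand. Then $M_0$ is of type II$_1$. By Theorem A, a nonzero summand of $M_0$ is the range of a conditional expectation on an injective algebra. This is a contradiction. For the statement on groups, recall that $L\Gamma$ is injective if and only if $\Gamma$ is amenable.

(2) Suppose $N$ is universal. After enlarging it, we may assume it is a II$_1$ factor with separable predual. By Theorem B, every II$_1$ factor with separable predual embeds in an amplification of $N\bar\otimes N^{op}\bar\otimes\mathcal R$. This factor is isomorphic to all its amplifications. That contradicts Ozawa's theorem that there is no separable universal II$_1$ factor [Oz1].

If there were only countably many isomorphism classes, the tensor product of a set of representing factors would be universal.

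(3) If $L_p(M)$ is crudely finitely representable in $S_p$, it embeds in an ultrapower $(S_p)_{\mathcal U}$. By Raynaud's theorem [Ra], this ultrapower is $L_p(N)$ with $N=((S_1)_{\mathcal U})^*$.

The algebra $N$ is a weak closure of the C\*-ultrapower of $B(\ell_2)$, so it has Kirchberg's property QWEP. This property passes to opposite algebras, amplifications, corners and ranges of conditional expectations. For a II$_1$ factor with separable predual, it is equivalent to embeddability in $\mathcal R^\omega$. See [Oz2] for these facts. Theorem A therefore shows that $M$ embeds in $\mathcal R^\omega$.

Conversely, $L_p(\mathcal R^\omega)$ embeds isometrically in an ultrapower of $L_p(\mathcal R)$, and $L_p(\mathcal R)$ is the closure of an increasing union of spaces $S_p^n$.

Finally, II$_1$ factors with separable predual that do not embed in $\mathcal R^\omega$ exist by [JNVWY]. ∎
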